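\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Pp}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\ee}{\mathrm e}
\newcommand{\Ht}{\widetilde H}
\newcommand{\B}{\mathcal B}
\newcommand{\Err}{\mathcal R}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\av}[1]{\langle#1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Spin}{Spin}

\title{Stability of the massive phase of two-dimensional\\ $O(n)$ models at the one-loop rate}
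\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pei showed that exponential decay in the classical Heisenberg model on $\Z^2$ survives an anisotropy of size
$e^{-C(1+\beta^2)}$. For the $O(n)$ model, renormalization predicts that it survives up to size
$e^{-4\pi\beta/(n-2)}$. Up to factors $e^{o(\beta)}$, we prove the predicted rate for every $n\ge4$ and the rate
$e^{-16\pi\beta/3}$ for $n=3$. The bounds hold under all boundary conditions, for couplings of either sign,
and for arbitrary bounded nearest-neighbour perturbations with a finite symmetry. In particular, the spin
correlation length of the isotropic model is at most $e^{(2\pi/(n-2)+o(1))\beta}$ for every $n\ge4$, and the
Berezinskii--Kosterlitz--Thouless threshold of the easy-plane Heisenberg model is at least
$(\frac3{16\pi}-o(1))|\log(1-\lambda)|$, three quarters of the prediction. An easy-axis anisotropy of size
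$e^{-(4\pi/n-\varepsilon)\beta}$ produces long-range order, so the exponent has the right order for every $n$. The proof
assumes no earlier decay estimate. It bounds the stiffness of a pinned square by that of a mixture of round
spheres, and shows that this class of bounds is preserved under a change of scale.
\end{abstract}

\section{Introduction}

\subsection{The model and the question}

Fix $n\ge3$. Give each nearest-neighbour edge $e=\{x,y\}$ of $\Z^2$ a coupling $b_e\in\R$ and a bounded
measurable function $W_e$ of two spins. We study spins $\sigma_x\in S^{n-1}$ with weight
\begin{equation}\label{eq:model}
\exp\Bigl(\sum_{e=\{x,y\}}\bigl[b_e\,\sigma_x\cdot\sigma_y+W_e(\sigma_x,\sigma_y)\bigr]\Bigr)
\end{equation}
against the uniform product measure. A subgraph with free boundary conditions is obtained by setting
$b_e=W_e=0$ on the missing edges, and a single-site term can be included in some $W_e$. We write
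$\av{\cdot}_{x,r}^{\bar\sigma}$ for the Gibbs law in which the spins at sup-distance at least $r$ from $x$ are fixed
to $\bar\sigma$.

For $b\equiv\beta$ and $W=0$, the one-loop calculation of Polyakov~\cite{Pol} and of Br\'ezin and
Zinn-Justin~\cite{BZ} predicts a correlation length $\xi=e^{(2\pi/(n-2)+o(1))\beta}$. Exponential decay at every
$\beta$ was proved recently in~\cite{OAn} and by Ding, Huang and Yang~\cite{DHY}. Anisotropy changes the picture
at low temperature. The \emph{$\lambda$-model}, with $n=3$ and edge weight
$\beta(\sigma^1_x\sigma^1_y+\sigma^2_x\sigma^2_y+\lambda\sigma^3_x\sigma^3_y)$, orders if $\lambda>1$~\cite{Mal,FL}. If $|\lambda|<1$, Garban
and de Montgolfier~\cite[Theorem~1.2]{GM} proved that it has a Berezinskii--Kosterlitz--Thouless (BKT) phase
for all $\beta$ above some $\bar\beta(\lambda)$. An anisotropy $\delta$ should be harmless as long as
$\beta\delta\xi^2\ll1$, which puts the transition at
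\begin{equation}\label{eq:pred}
\beta\sim\frac{n-2}{4\pi}\,|\log\delta|\qquad(\delta\to0);
\end{equation}
see~\cite{HT} and~\cite[\S1.3]{Pei}.

Pei~\cite[Theorem~1.1]{Pei} proved that for every $\beta$ some anisotropy $\delta(\beta)>0$ is harmless, for free
boundary conditions and $b_e\in[0,\beta]$. For $n=3$ that paper reaches $\beta\le c|\log\delta|^{1/2}$
\cite[Theorem~1.6]{Pei}. For $n\ge4$ it reaches $\beta\le(1-\varepsilon)|\log\delta|/(2\pi)$, conditionally on estimates
from~\cite{OA4}; see~\cite[Theorem~1.5]{Pei}. We ask how much of~\eqref{eq:pred} can be proved.

\subsection{Results near isotropy}

Put
\[
\gamma_n=n-2\quad(n\ge4),\qquad\gamma_3=\tfrac34 .
\]

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $\varepsilon>0$, and let $\Gamma$ be a finite subgroup of $SO(n)$. There is $C<\infty$ such that, with
\[
\Xi(\beta)=C\exp\Bigl((1+\varepsilon)\frac{2\pi\beta}{\gamma_n}\Bigr),
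\]
the following holds for every $\beta>0$. Suppose that $|b_e|\le\beta$, $|W_e|\le\Xi(\beta)^{-2}$ and
$W_e(Rs,Rs')=W_e(s,s')$ for all $e$ and all $R\in\Gamma$. Let $O$ be a bounded measurable function on $S^{n-1}$ with
$\sum_{R\in\Gamma}O\circ R=0$. Then for all $x\in\Z^2$, $r\ge1$ and $\bar\sigma$,
\[
\bigl|\av{O(\sigma_x)}_{x,r}^{\bar\sigma}\bigr|\le15\,\|O\|_\infty\,e^{-r/\Xi(\beta)} .
\]
\end{theorem}

Taking for $\Gamma$ the diagonal matrices in $SO(n)$ gives the following quantitative form
of~\cite[Theorems~1.1 and~1.3]{Pei}.

\begin{corollary}\label{cor:aniso}
Let $\delta(\beta)=(2\beta)^{-1}\Xi(\beta)^{-2}$, and consider the weight
\[
\exp\Bigl(\sum_eb_e\sum_i\lambda_e^i\sigma_x^i\sigma_y^i+\sum_x\sum_ic_{x,i}(\sigma_x^i)^2\Bigr),\qquad
|b_e|\le\beta,\quad|\lambda_e^i-1|\le\delta(\beta),\quad|c_{x,i}|\le\beta\delta(\beta).
\]
On every finite subgraph with free boundary conditions, on every square torus, and in every infinite-volume
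Gibbs measure, $\av{\sigma_x^i}=0$ and $|\av{\sigma_x^i\sigma_y^j}|\le15\,e^{-\|x-y\|_\infty/\Xi(\beta)}$ for all $i,j,x,y$.
\end{corollary}

The alignment condition on single-ion terms in~\cite[Theorem~1.3]{Pei} is not needed.

\subsection{Rates}

\begin{corollary}\label{cor:rate}
For $\varepsilon>0$ and all sufficiently small $\delta$, the conclusion of Corollary~\ref{cor:aniso} holds for
anisotropies of size $\delta$ at every $\beta\le(1-\varepsilon)\gamma_n|\log\delta|/(4\pi)$. In particular, every BKT threshold of the
$\lambda$-model satisfies
\[
\liminf_{\lambda\uparrow1}\frac{\bar\beta(\lambda)}{|\log(1-\lambda)|}\ge\frac3{16\pi}.
\]
\end{corollary}

For $n\ge4$ this is the whole range predicted by~\eqref{eq:pred}. For $n=3$ it is three quarters of that range;
we do not reach the predicted constant $1/(4\pi)$. In the other direction we prove the following.

\begin{theorem}\label{thm:order}
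Let $\varepsilon\in(0,1)$, let $\beta$ be sufficiently large, and let $e^{-(1-\varepsilon)4\pi\beta/n}\le\delta\le1$. The model with edge
weight $\beta(\sigma_x\cdot\sigma_y+\delta\sigma_x^1\sigma_y^1)$ has long-range order:
$\liminf|\mathbb T|^{-2}\sum_{x,y\in\mathbb T}\av{\sigma^1_x\sigma^1_y}>0$ along a sequence of growing square tori $\mathbb T$.
\end{theorem}

If $\beta_c(\delta)$ is the infimum of the $\beta$ at which this easy-axis model has long-range order, then
\[
\frac{\gamma_n}{4\pi}\le\liminf_{\delta\downarrow0}\frac{\beta_c(\delta)}{|\log\delta|}\le\limsup_{\delta\downarrow0}\frac{\beta_c(\delta)}{|\log\delta|}\le\frac n{4\pi},
\]
and the ratio of the two bounds tends to $1$ as $n\to\infty$.

Theorem~\ref{thm:main} also gives new bounds when $W=0$. The table lists the coefficient of $\beta$ in the
logarithm of the decay length, among bounds that are uniform in the couplings.
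\begin{center}
\begin{tabular}{lccc}
&$n=3$&$n=4$&$n\ge5$\\\hline
earlier work&$4\pi-\eta$ \cite[\S2]{OA3}&$\pi$ \cite[\S3]{OA4}&$\pi$ \cite{Pei}, from~\cite{OA4}\\
Theorem~\ref{thm:main}&$8\pi/3$&$\pi$&$2\pi/(n-2)$\\
prediction&$2\pi$&$\pi$&$2\pi/(n-2)$
\end{tabular}
\end{center}
Here $\eta>0$ is not specified in the statement in~\cite{OA3}. For constant couplings and the periodic state,
\cite{OA3} and~\cite{OA4} reach the predicted scale for $n=3$ and $n=4$ by exact block renormalization. Those
finer results do not treat perturbations or other boundary conditions.

\subsection{Sources}

The proof of Theorem~\ref{thm:main} quotes only the disagreement coupling of van den Berg and Maes~\cite{BM}
and the fact that $\pi_1$ and $\pi_2$ of $\Spin(n)$ vanish. It uses no statement of~\cite{OAn,OA4,OA3,DHY,Pei}, but it
owes them several ideas.
\begin{itemize}
\item Extracting a logarithm from two non-commuting rotations is the idea of~\cite{OAn}.
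\item Iterating an upper bound on the stiffness of pinned cells by the law of total variance comes
from~\cite[\S3]{OA4} and~\cite[\S2]{OA3}. So do Lemma~\ref{lem:current} and the coarse orientations of
Section~\ref{sec:decay}, of which we use a discrete version.
\item Treating the anisotropy as a bounded perturbation at one scale, and averaging only over the symmetry
that survives, are from~\cite[\S7]{Pei}.
\end{itemize}
The new ingredients are the class of majorants~\eqref{eq:kappa}, Lemma~\ref{lem:hminus}, and the stiffness
inequality of Section~\ref{sec:step}. Theorem~\ref{thm:order} uses Gaussian domination~\cite{FSS} and the
chessboard estimate~\cite{FILS}. Its method, contours controlled by infrared bounds, goes back to Bricmont and
Fontaine~\cite{BF}, who applied it to anisotropic rotators. We include the proof to make the constant explicit.

\subsection{Idea of the proofs}

The stiffness of a square is the second derivative of its free energy with respect to a constant twist
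$A\in\mathfrak{so}(n)^2$. The iterations in~\cite{OA4,OA3} bound it by a multiple of the identity. On $S^3$ this loses
nothing, because left multiplications move all spins at the same speed. On other spheres it does lose: a
square ordered along $s$ has stiffness $\kappa\sum_\mu|A_\mu s|^2$, which vanishes on the rotations fixing $s$.

We bound the stiffness instead by a mixture of such forms, $\sum_\mu\tr(A_\mu\tp A_\mu N)$ with $N\ge0$, and we follow
$\tr N$. The stiffness of a large square is the average of the stiffnesses of its cells minus the variance of a
current. We bound the variance from below by testing it against a quadratic expression in the generators of
local rotations. A second inequality, of Mermin--Wagner type~\cite{Mer}, pays for the gap between the
stiffness and its majorant. A third shows that the new matrix $N$ is again nonnegative. The three leave a
quadratic expression in $N$, and Lemma~\ref{lem:algebra} shows that for $n\ge4$ no mixture does worse than a
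single sphere. As a result $\tr N$ drops by $\gamma_n/(2\pi)$ per unit of logarithmic scale, until it is small.

Section~\ref{sec:cells} treats one cell and Section~\ref{sec:many} a square made of many cells.
Section~\ref{sec:step} proves and iterates the stiffness inequality. Section~\ref{sec:decay} deduces
Theorem~\ref{thm:main} and the corollaries, and Section~\ref{sec:order} proves Theorem~\ref{thm:order}.

\section{Currents and stiffness of a pinned cell}\label{sec:cells}

In Sections~\ref{sec:cells}--\ref{sec:step}, $W=0$, $|b_e|\le\beta$, and $\beta$ is large. Constants $C$ do not depend on
$\beta$, the scale, the couplings or the boundary spins.

Let $\g=\mathfrak{so}(n)$ and $x\wedge y=xy\tp-yx\tp$. The letters $T,T'$ always run over the basis
$\mathbf e_i\wedge\mathbf e_j$, $i<j$, which we declare orthonormal. Then
\begin{equation}\label{eq:casimir}
\sum_TTx\,(Ty)\tp=(x\cdot y)I-yx\tp,\qquad\sum_T[[S,T],T]=-2(n-2)S\quad(S\in\g).
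\end{equation}
Since $n\ge3$, each $T$ can be written $T=[S_1,S_2]$ with $[T,S_2]=-S_1$ and $[S_1,T]=-S_2$, where $S_1,S_2$ are
basis elements up to sign.

A \emph{cell} $c$ of side $\ell$ is a translate of $\{0,\dots,\ell\}^2$, and its boundary is its \emph{ring}. It owns the
$2\ell^2$ positively oriented edges $e=(x,y)$ that start in the corresponding translate of $\{0,\dots,\ell-1\}^2$.
These include all edges meeting its interior, and the cells of a tiling own disjoint sets of edges. Let
$\av\cdot_c$ be the Gibbs law of the interior spins given the ring spins. \emph{Cell coordinates} identify $c$
with a unit square; the norms $C^1$ and $C^2$ refer to them.

For a $\g$-valued one-form $A=A_1dx^1+A_2dx^2$ put $A_e=\int_eA$ and, summing over the edges of $c$,
\[
j_c(A)=\sum_eb_e\,\sigma_x\cdot A_e\sigma_y,\qquad J_c(A)=\av{j_c(A)}_c .
\]
The \emph{stiffness} of $c$ is the symmetric bilinear form on constant one-forms $A,B\in\g^2$ given by
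\begin{equation}\label{eq:H}
H_c(A,B)=-\tfrac12\sum_eb_e\av{\sigma_x\cdot(A_eB_e+B_eA_e)\sigma_y}_c-\Cov_c\bigl(j_c(A),j_c(B)\bigr).
\end{equation}
Both $J_c$ and $H_c$ are smooth functions of the ring spins.

\begin{lemma}[current bound]\label{lem:current}
$\av{j_c(A)^4}_c^{1/4}\le C\beta\log(2\ell)\|A\|_{C^1}$.
\end{lemma}
\begin{proof}
First let $Q$ be a square whose double lies inside the cell, and use coordinates in which $Q$ has side $1$ and
the lattice spacing is $h\le1$. Let $A=\psi\,T\,dx^\mu$, with $\psi$ supported in $Q$ and $\|\psi\|_{C^1}\le\frac12$ in these
coordinates. Write $T=[S_1,S_2]$. Choose $f$ supported in $2Q$, with bounded gradient and $df=dx^\mu$ on $Q$, and put
$\varphi=\arcsin\psi$ and $g_\pm=e^{\pm fS_1}e^{\pm\varphi S_2}$. Then
\[
g_\pm^{-1}dg_\pm=\pm(S_1\cos\varphi\pm T\sin\varphi)\,df\pm S_2\,d\varphi,
\]
and these two forms add up to $2A$. The substitution $\sigma\mapsto g_\pm\sigma$ fixes the ring and preserves the
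reference measure. It changes the exponent of the weight by
\[
\sum_eb_e\,\sigma_x\cdot\bigl(g_\pm(x)^{-1}g_\pm(y)-I\bigr)\sigma_y=j_c(g_\pm^{-1}dg_\pm)+O(\beta),
\]
since $O(h^{-2})$ edges each carry an error $O(\beta h^2)$. Hence $\av{\exp j_c(g_\pm^{-1}dg_\pm)}_c\le e^{C\beta}$, and
$\av{e^{j_c(A)}}_c\le e^{C\beta}$ by Cauchy--Schwarz. The same holds for $-A$, so the $L^4$ norm of $j_c(A)$ is at most $C\beta$.

In general let $\|A\|_{C^1}\le1$ and split $A$ by a Whitney partition of unity, stopped a bounded number of lattice
steps from the ring. For each of $O(\log2\ell)$ dyadic sizes $r$ there are $O(1/r)$ pieces, and each has norm
$O(r)$ in its own coordinates. The remaining strip has $O(\ell)$ edges, each contributing $O(\beta/\ell)$.
\end{proof}

For a smooth $\g$-valued function $u$ let $V_uF(\sigma)=\frac d{d\tau}F(e^{\tau u}\sigma)|_{\tau=0}$, where the rotation acts site by
site. By invariance of the reference measure,
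\begin{equation}\label{eq:diff}
V_u(\sigma_x\cdot Y\sigma_y)=\sigma_x\cdot\bigl(Yu(y)-u(x)Y\bigr)\sigma_y,\qquad
V_u\av F_c=\av{V_uF}_c+\Cov_c\bigl(F,j_c(du)\bigr)
\end{equation}
for every matrix $Y$. Define the bilinear expression $\Ht_c(A,u)$ by
\begin{equation}\label{eq:Ht}
V_uJ_c(A)=J_c([A,u])-\Ht_c(A,u).
\end{equation}

\begin{lemma}[derivatives]\label{lem:deriv}
\begin{enumerate}
\item[(a)] $\Ht_c(A,u)=0$ if $u$ is constant, and $\Ht_c(A,u)=H_c(A,du)$ if $A$ is constant and $u$ is affine.
\item[(b)] For constant $S\in\g$, $V_S\Ht_c(A,u)=\Ht_c([A,S],u)+\Ht_c(A,[u,S])$.
\item[(c)] If $\ell\le e^{10\beta}$ and $0\le k\le3$, then $|V_{u_1}\cdots V_{u_k}J_c(A)|\le C\beta^8\|A\|_{C^1}\prod_i\|u_i\|_{C^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bar u_e=\frac12(u(x)+u(y))$. Then $A_eu(y)-u(x)A_e=[A_e,\bar u_e]+\frac12(A_e(du)_e+(du)_eA_e)$, and
$[A_e,\bar u_e]=[A,u]_e$ in both cases of~(a). So (a) follows from~\eqref{eq:diff}. Part~(b) follows from~(a),
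the relation $[V_S,V_u]=V_{[u,S]}$ and the Jacobi identity.

For (c), normalize all norms to $1$. By~\eqref{eq:diff}, the derivative is a sum of joint cumulants of order at
most $4$ of iterated derivatives of $j_c(A)$ and of the $j_c(du_i)$. If $Y=B_e+O(\ell^{-2})$ with $\|B\|_{C^1}\le C$, then
$Yu(y)-u(x)Y=[B,u]_e+O(\ell^{-2})$. So each iterated derivative equals $j_c(B)+O(\beta)$ for some $B$ with
$\|B\|_{C^1}\le C$. Its $L^4$ norm is at most $C\beta^2$ by Lemma~\ref{lem:current}.
\end{proof}

For a symmetric $n\times n$ matrix $N$, for $S,S'\in\g$ and for $A,B\in\g^2$, put
\[
P_N(S,S')=\tr(S\tp S'N),\qquad P_N(A,B)=P_N(A_1,B_1)+P_N(A_2,B_2).
\]
Let $\kappa(\ell)$ be the least number such that, for all couplings and all ring spins of a cell of side $\ell$,
\begin{equation}\label{eq:kappa}
H_c\le P_N\quad\text{for some }N\ge0\text{ with }\tr N\le\kappa(\ell).
\end{equation}
We fix the notation $\Theta=\beta^{20}$.

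\begin{lemma}[majorants]\label{lem:select}
\begin{enumerate}
\item[(a)] $\kappa(\lceil\beta\rceil)\le\beta+3$.
\item[(b)] Let $\ell\le e^{10\beta}$ and $\kappa(\ell)+\beta^{-1}\le\kappa\le2\beta$. There is a smooth function $N_c\ge0$ of the ring spins
with $\tr N_c=\kappa$, $H_c\le P_{N_c}$, and $V_SN_c=[S,N_c]$ for constant $S$. The quantities $\Ht_c,H_c,N_c$ and their first
two $V$-derivatives are bounded by $\Theta$ times the product of the norms of their arguments, with $C^1$ norms for
forms and $C^2$ norms for functions.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Drop the variance in~\eqref{eq:H} and use $|A_e\sigma_x\cdot A_e\sigma_y|\le\frac12(|A_e\sigma_x|^2+|A_e\sigma_y|^2)$. This gives
$H_c\le P_N$ with $N=\beta\ell^{-2}\sum_{x\in c}\av{\sigma_x\sigma_x\tp}_c$, whose trace is $\beta(1+1/\ell)^2$.

(b) Let $\mathcal C$ be the set of forms lying below some $P_N$ with $N\ge0$ and $\tr N=\kappa-\beta^{-1}$. Cut the space of
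forms into cubes of diameter $d=(2n\beta)^{-1}$ in operator norm. To each cube assign such a matrix $N$, belonging
to a nearest point of $\mathcal C$. Mollify this function at scale $d$, and average it over $SO(n)$ to make it
equivariant. The result $\mathcal N$ satisfies $H\le P_{\mathcal N(H)}+3d|\cdot|^2$ on $\mathcal C$, and its first two derivatives
are $O(\beta^3)$. Since $P_I=2|\cdot|^2$, the matrix $N_c=\mathcal N(H_c)+(n\beta)^{-1}I$ works. The bounds follow from
Lemma~\ref{lem:deriv}.
\end{proof}

We write $P_c=P_{N_c}$ and $D_c=P_c-H_c\ge0$. Each of the forms $K_c=H_c,P_c,D_c$ satisfies
\begin{equation}\label{eq:cov}
V_SK_c(A,B)=K_c([A,S],B)+K_c(A,[B,S])\qquad(S\text{ constant}).
\end{equation}

\section{A square made of many cells}\label{sec:many}

Let $\ell$ and $\kappa$ be as in Lemma~\ref{lem:select}(b). Tile a cell $\Lambda$ of side $M\ell$ by $M^2$ cells of side $\ell$, and let
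$\av\cdot=\av\cdot_\Lambda$. From now on we use coordinates in which $\Lambda=[0,1]^2$, so the small cells have side $a=1/M$. Let
$x_c$ be their centres. Put $J=\sum_cJ_c$ and $\Ht=\sum_c\Ht_c$. For a family $K=(K_c)$ of forms on $\g^2$ put
\[
K(A,B)=\sum_ca^2K_c\bigl(A(x_c),B(x_c)\bigr).
\]
The cell interiors are independent given the rings. By the law of total variance, for constant $A$,
\begin{equation}\label{eq:total}
H_\Lambda(A,A)=\av{H(A,A)}-\Var J(A).
\end{equation}
For $u$ vanishing on $\partial\Lambda$ put $X(u)=-J(du)$. Integration by parts and~\eqref{eq:Ht} give, for smooth
functions $F$ of the ring spins,
\begin{equation}\label{eq:ibp}
\av{V_uF}=\av{F\,X(u)},\qquad V_uX(v)=\Ht(dv,u)-J([dv,u]).
\end{equation}
All expressions are extended complex-multilinearly.

Given $1\le R\le M$, let $|B|_c=\sup_c(|B|+R^{-1}|\nabla B|)$. Subtract from $B$ its value at $x_c$, and from $v$ its affine
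Taylor polynomial. Lemmas~\ref{lem:deriv}(a) and~\ref{lem:select}(b) then give
\begin{equation}\label{eq:freeze}
\bigl|\Ht_c(B,v)-a^2H_c(B(x_c),dv(x_c))\bigr|\le C\Theta Ra\cdot a^2|B|_c|dv|_c .
\end{equation}

\emph{Fixed choices.} Until the end of Section~\ref{sec:step} fix $\eta\in(0,\frac1{100})$ and $\chi\in C_c^\infty((0,1)^2)$ with
$0\le\chi\le1$ and $\int\chi^2>1-\eta$. Constants may depend on them. Put $\chi_c=\chi(x_c)$ and
\[
L=e^{\sqrt\beta},\qquad M=\lceil\beta^{100}L\rceil,\qquad
t=\sum_{p\in2\pi\Z^2,\ 0<|p|\le L}\frac1{|p|^2}=\frac{\log L}{2\pi}+O(1).
\]
Frequencies always lie in $2\pi\Z^2$. We write $\ee_r(x)=e^{ir\cdot x}$ and $|r|_+=\max\{1,|r|\}$. The parameter $R$ ranges over
$[L,6\beta L]$, so $\Theta Ra\le\beta^{-70}$, whereas $\kappa\ge\beta^{-1}$.

Let $h_c=|H_c|+\kappa$ if $c$ meets $\supp\chi$, and $h_c=0$ otherwise. Suppose that $B$ is supported in $\supp\chi$ and that
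$|\nabla^ku|\le CR^k$ for $k\le2$. Splitting off $u(x_c)$ and using Lemma~\ref{lem:deriv}(b) and~\eqref{eq:freeze}, we get
\begin{equation}\label{eq:hbound}
|\Ht_c(B,v)|+|V_u\Ht_c(B,v)|\le Ca^2h_c|B|_c|dv|_c .
\end{equation}

Partition $\Lambda$ into squares $Q$ of side $1/\lceil R\rceil$. For weights $w_c\ge0$ let
\[
\|w\|_R^2=\sum_Q|Q|\Bigl(|Q|^{-1}\sum_{x_c\in Q}a^2w_c\Bigr)^2 .
\]

\begin{lemma}[Bessel inequalities]\label{lem:bessel}
Trigonometric polynomials $\phi$ with frequencies at most $2R$ satisfy
$\sum_Q|Q|\max_{x_c\in Q}|\phi|_c^2\le C\|\phi\|_{L^2}^2$. For a linear functional $\Upsilon$ on them:
\begin{enumerate}
\item[(a)] if $|\Upsilon(\phi)|\le\sum_ca^2w_c|\phi|_c$, then $\sum_{|r|\le2R}|\Upsilon(\ee_r)|^2\le C\|w\|_R^2$;
\item[(b)] if $|\Upsilon(\phi)|\le\sum_ca^2w_c(|\phi|_c+|d\phi|_c)$, then $\sum_{|r|\le2R}|r|_+^{-2}|\Upsilon(\ee_r)|^2\le C\|w\|_R^2$.
\end{enumerate}
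\end{lemma}
\begin{proof}
Apply Sobolev's inequality on each $3Q$ and use $\|\nabla^k\phi\|_{L^2}\le(2R)^k\|\phi\|_{L^2}$. Parts (a) and~(b) follow by
Cauchy--Schwarz and duality.
\end{proof}

The stiffness of a cell can be very negative. The next lemma shows that this does not survive averaging.

\begin{lemma}[two-sided bound]\label{lem:twosided}
$\av{\|h\|_R^2}\le C\kappa^2$. In particular $\sum_ca^2\av{h_c}\le C\kappa$.
\end{lemma}
\begin{proof}
Fix $T$, $\mu$, and a square $Q$ containing some $x_c$ with $h_c\ne0$. Take $u=fT$ with $f$ supported in $3Q$,
$df=R\,dx^\mu$ on $Q$, and $|\nabla^kf|\le CR^k$. Put $Y=V_uX(u)=\Ht(du,u)$. By~\eqref{eq:freeze},
$Y=H(du,du)+O(\beta^{-70})$, so $Y\le C\kappa$. The derivative $V_T$ commutes with $V_u$ and annihilates $\Ht_c(du,u)$. We may
therefore replace $u$ by $u-u(x_c)$ throughout $V_u^2\Ht_c(du,u)$, which gives $|V_u^2Y|\le C\Theta(Ra)^2$.
By~\eqref{eq:ibp}, $\av{X(u)^2}=\av Y\le C\kappa$ and
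\[
\av{Y^2}=\av{X(u)^2Y}-\av{V_u^2Y}\le C\kappa^2 .
\]
Finally $0\le R^2\sum_{x_c\in Q}a^2D_c(Tdx^\mu,Tdx^\mu)\le D(du,du)\le C\kappa-Y$. Sum over $T$ and $\mu$, and use
$h_c\le C(\kappa+\tr D_c)$.
\end{proof}

Large currents can also occur, but not on many scales at once.

\begin{lemma}[currents in $H^{-1}$]\label{lem:hminus}
Let $f$ be a fixed smooth function supported in $\supp\chi$, and put
$\Sigma(R)=\sum_T\sum_{|r|\le R}|r|_+^{-2}\av{|J(\ee_r\,df\,T)|^2}$. Then $\Sigma(3L)\le C(\kappa^2+\kappa t)$.
\end{lemma}
\begin{proof}
We may take $f$ real. Fix $T=[S_1,S_2]$ and a real cutoff $\chi_1\in C_c^\infty((0,1)^2)$ equal to $1$ near $\supp\chi$. Let
$Y=X(fS_1)$. By~\eqref{eq:ibp} and~\eqref{eq:freeze}, $\av{Y^2}\le C\kappa$. For $|r|\le R$ put $u_r=\chi_1\ee_rS_2$ and $U_r=V_{u_r}$.
These derivatives commute. Define
\[
I_1=\sum_r\frac{\av{|U_rY|^2}}{|r|_+^2},\qquad I_2=\sum_{r,r'}\frac{\av{|U_{r'}U_rY|^2}}{|r|_+^2|r'|_+^2},\qquad
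\zeta_r=\frac{U_{-r}Y}{|r|_+^2},\qquad Z=\sum_r\bigl(X(u_r)\zeta_r-U_r\zeta_r\bigr).
\]
Integration by parts gives $I_1=\av{YZ}$ and
\[
\av{Z^2}=\sum_{r,r'}\av{\zeta_r\zeta_{r'}U_rX(u_{r'})}+\sum_{r,r'}\av{U_r\zeta_{r'}\,U_{r'}\zeta_r}.
\]
The second sum is at most $I_2$. The first is $\av{\Ht(du,u)}$ for the real random function $u=\sum_r\zeta_ru_r$. It is at
most $C\kappa I_1$, by~\eqref{eq:freeze}, the bound $H_c\le P_c$ and Lemma~\ref{lem:bessel}. Hence
$I_1^2\le C\kappa(\kappa I_1+I_2)$.

By~\eqref{eq:Ht} and~\eqref{eq:ibp},
\begin{align*}
U_rY&=-J(\ee_r\,df\,T)+\Ht(df\,S_1,u_r),\\
U_{r'}U_rY&=J(\ee_{r+r'}\,df\,S_1)+\Ht(\ee_r\,df\,T,u_{r'})+U_{r'}\Ht(df\,S_1,u_r).
\end{align*}
Each $\Ht$-term is estimated by~\eqref{eq:hbound} and Lemmas~\ref{lem:bessel}(b) and~\ref{lem:twosided}, summing first
over the frequency in the second argument of $\Ht$. Since $\sum_{|r|\le R}|r|_+^{-2}\le Ct$ and
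$\sum_{r+r'=p}|r|_+^{-2}|r'|_+^{-2}\le Ct|p|_+^{-2}$, we obtain
\[
\Sigma(R)\le2\sum_TI_1+C\kappa^2,\qquad I_2\le Ct\bigl(\Sigma(2R)+\kappa^2\bigr).
\]
Thus $\Sigma(R)\le\alpha+\sqrt{\alpha\Sigma(2R)}$ with $\alpha=C(\kappa^2+\kappa t)$. The function $y(R)=\max\{1,\Sigma(R)/\alpha\}$ then satisfies
$y(R)\le2\sqrt{y(2R)}$. Lemma~\ref{lem:deriv}(c) gives the crude bound $y(R)\le e^{C\beta}$ on the whole range of $R$.
Iterating $k$ times, with $\beta\le2^k<2\beta$, gives $y(3L)\le4e^{C}$.
\end{proof}

\section{The stiffness inequality}\label{sec:step}

Put $\tau_n=n-2$ for $n\ge4$ and $\tau_3=\frac43$, so that $\gamma_n=(n-2)^2/\tau_n$. Put $\Err=\kappa^2\sqrt t+\kappa t^2$.

\begin{proposition}[one change of scale]\label{prop:step}
Let $\ell\le e^{10\beta}$, $\kappa(\ell)+\beta^{-1}\le\kappa\le2\beta$ and $\beta^{-2}\le\theta\le\min\{1/\kappa,1/t\}$. Then
\[
\kappa(M\ell)\le\kappa-2(1-\eta)(n-2)\,\theta\kappa t+\tau_n\theta^2\kappa^2t+C\theta^2\Err .
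\]
\end{proposition}

\subsection{Test functions}

Fix $A\in\g^2$ with $|A|=1$ and a unit vector $z\in\R^n$. Write $p\cdot A=p_1A_1+p_2A_2$ and $f_p=\chi\ee_p$. For $0<|p|\le L$
define the kernels
\begin{align*}
m_p(x,y)&=-\chi(x)\chi(y)\frac{\sin p\cdot(x-y)}{|p|^4}\sum_T[p\cdot A,T]\otimes T,\\
g_p(x,y)&=\chi(x)\chi(y)\frac{\cos p\cdot(x-y)}{|p|^2}\sum_TT\otimes T .
\end{align*}
Each is a real symmetric tensor, that is, a finite sum of products $u\otimes u'$ of $\g$-valued functions which is
invariant under exchange of the factors. Moreover $m_p(x,x)=0$. Their sums over $p$ are
\begin{equation}\label{eq:fourier}
m=\sum_{p,T}\frac i{|p|^4}\,f_p[p\cdot A,T]\otimes f_{-p}T,\qquad g=\sum_{p,T}\frac1{|p|^2}\,f_pT\otimes f_{-p}T .
\end{equation}
The symbol $\sum_m$ denotes contraction of an expression bilinear in $(u,u')$ with $m$. A second contraction
uses the letters $(v,v')$. Define
\[
G=\sum_m\bigl(X(u)X(u')-V_uX(u')\bigr),\qquad\xi=\sum_mu\,X(u'),\qquad\varpi=\sum_gu\,X(u').
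\]
Thus $G$ is a random variable, and $\xi,\varpi$ are random $\g$-valued functions. By~\eqref{eq:ibp},
\begin{equation}\label{eq:G}
\av{GF}=\sum_m\av{V_uV_{u'}F},\qquad\av G=0 .
\end{equation}

On a cell $c$, let $m_p^c$ and $g_p^c$ be obtained by replacing $\chi$ by $\chi_c$, the sine by its argument and the cosine
by $1$. Measure a tensor by the infimum of $\sum\|u\|_{C^2}\|u'\|_{C^2}$ over its representations, in cell coordinates.
Write $p\cdot(x-y)=p\cdot(x-x_c)-p\cdot(y-x_c)$ and use the addition formulas. This gives
\begin{equation}\label{eq:local}
\|m_p^c\|\le\frac{Ca}{|p|^2},\qquad\|m_p-m_p^c\|\le\frac{CLa^2}{|p|^2},\qquad
\|g_p^c\|\le\frac C{|p|^2},\qquad\|g_p-g_p^c\|\le\frac{CLa}{|p|^2}.
\end{equation}
Every product in $m_p^c$ has one constant factor and one factor linear in $x-x_c$. By lattice symmetry,
$\sum_pp_\mu p_\nu|p|^{-4}=\frac t2\delta_{\mu\nu}$. So, with $\alpha_T(x)=[(x-x_c)\cdot A,T]$,
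\begin{equation}\label{eq:lead}
\sum_pm_p^c=-\frac t2\chi_c^2\sum_T(\alpha_T\otimes T+T\otimes\alpha_T),\qquad\sum_pg_p^c=t\chi_c^2\sum_TT\otimes T .
\end{equation}
For a form $K$ on $\g^2$ let
\[
\Phi(K)=\sum_TK([A,T],[A,T])-(n-2)K(A,A).
\]

\begin{lemma}[linear terms]\label{lem:linear}
Up to errors $O(\beta^{-60})$,
\begin{align*}
\av{G\,J(A)}&=t\sum_ca^2\chi_c^2\av{\Phi(H_c)},\\
\av{D_c(A,d\xi(x_c))}&=-\tfrac t2\chi_c^2\av{\Phi(D_c)-(n-2)D_c(A,A)},\\
\av{z\cdot N_c\varpi(x_c)z}&=-t\chi_c^2\av{\kappa-n\,z\cdot N_cz}.
\end{align*}
\end{lemma}
\begin{proof}
After integration by parts, the left sides are the expectations of
\[
\sum_c\sum_mV_uV_{u'}J_c(A),\qquad\sum_mV_{u'}D_c(A,du(x_c)),\qquad\sum_gz\cdot(V_{u'}N_c)u(x_c)z .
\]
By~\eqref{eq:local}, replacing $m$ and $g$ by~\eqref{eq:lead} costs $O(\Theta tLa)$ in each case. Now
\[
V_uV_{u'}J_c(A)=J_c([[A,u'],u])-\Ht_c([A,u'],u)-V_u\Ht_c(A,u').
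\]
The first term contracts to zero, because the kernel vanishes on the diagonal. Since $d\alpha_T=[A,T]$,
Lemma~\ref{lem:deriv} turns the other two into
\[
\tfrac t2a^2\chi_c^2\sum_T\bigl\{2H_c([A,T],[A,T])+H_c(A,[[A,T],T])\bigr\}=ta^2\chi_c^2\,\Phi(H_c).
\]
The second expression becomes $-\frac t2\chi_c^2\sum_TV_TD_c(A,[A,T])$, and the third becomes
$t\chi_c^2\sum_Tz\cdot[T,N_c]Tz$. Evaluate them by~\eqref{eq:cov} and~\eqref{eq:casimir}.
\end{proof}

Put $\mathsf N(u,v)=\sum_ca^2\,u(x_c)z\cdot N_cv(x_c)z$. For families $K,K'$ put
\[
\B(K,K')=\sum_m\sum_mK(du,dv)K'(du',dv'),\qquad\B'(K)=\sum_g\sum_g\mathsf N(u,v)K(du',dv').
\]
The form $\B$ is symmetric. In a basis of real functions, $\B(D,D)=\tr(mDmD)$ and $\B'(D)=\tr(g\mathsf NgD)$. Since
$D,\mathsf N\ge0$ and $m,g$ are symmetric,
\begin{equation}\label{eq:pos}
\B(D,D)\ge0,\qquad\B'(D)\ge0 .
\end{equation}

\begin{lemma}[quadratic terms]\label{lem:quad}
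Up to errors $O(\Err)$,
\[
\av{G^2}=2\av{\B(H,H)},\qquad\av{D(d\xi,d\xi)}=\av{\B(D,H)},\qquad\av{\mathsf N(\varpi,\varpi)}=\av{\B'(H)}.
\]
\end{lemma}
\begin{proof}
\emph{Step 1 (integration by parts).} Expand each left side as a sum over pairs of frequencies $p,q$. By
symmetry we treat $|p|\ge|q|$, with $(u,u')$ belonging to $p$ and $(v,v')$ to $q$. We always integrate by parts first
in the higher frequency. By~\eqref{eq:G} and the symmetry of the tensors, the contribution to $\av{G^2}$ is the
contraction of
\begin{equation}\label{eq:GG}
2\av{V_uX(v)\,V_{u'}X(v')}+\av{(2V_vV_uV_{u'}-V_uV_{u'}V_v)X(v')}.
\end{equation}
The other two contributions are the contractions of
\begin{equation}\label{eq:FXX}
\av{F\,X(u')X(v')}=\av{F\,V_{u'}X(v')}+\av{V_{v'}V_{u'}F},\qquad F=D(du,dv)\ \text{ or }\ F=\mathsf N(u,v).
\end{equation}

\emph{Step 2 (local terms).} We show that the last terms of~\eqref{eq:GG} and~\eqref{eq:FXX} total $O(\kappa t^2)$. If
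$(v_1,v_2,v_3)$ is a permutation of $(u,u',v)$, then~\eqref{eq:Ht} gives
\begin{multline*}
V_{v_1}V_{v_2}V_{v_3}J_c(dv')=J_c([[[dv',v_3],v_2],v_1])-\Ht_c([[dv',v_3],v_2],v_1)\\
-V_{v_1}\Ht_c([dv',v_3],v_2)-V_{v_1}V_{v_2}\Ht_c(dv',v_3).
\end{multline*}
The first term contracts to zero, since $m_p(x,x)=0$. In the others replace $m_p,m_q$ by $m_p^c,m_q^c$.
By~\eqref{eq:local} this costs $O(\Theta La\cdot a^2|p|^{-2}|q|^{-2})$ per cell. A term now vanishes unless $v'$ and the second
argument of $\Ht_c$ are the two linear functions. The remaining two functions are then constant, so
Lemma~\ref{lem:deriv} bounds the term by $Ca^2h_c|p|^{-2}|q|^{-2}$.

The same replacement applies to $V_{v'}V_{u'}F$. There only terms with $u'$ and $v'$ constant survive, and they obey
the same bound by~\eqref{eq:cov} and $V_SN_c=[S,N_c]$. Sum over $p,q,c$ and use Lemma~\ref{lem:twosided}.

\emph{Step 3 (the products).} By~\eqref{eq:fourier} it suffices to consider $u=f_pT$ and $v=f_qT'$. For an array
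$Y$ indexed by such pairs put
\[
\|Y\|_*^2=\sum_{|p|\ge|q|}\ \sum_{T,T'}\frac{\av{|Y(u,v)|^2}}{|p|^3|q|^3}.
\]
We have $df_p=\ee_p(i\chi\,p\cdot dx+d\chi)$. So Lemma~\ref{lem:bessel}(a) provides numbers $\hat h(r)$ with
\begin{equation}\label{eq:hhat}
|H(du,dv)|+|D(du,dv)|+|p||q||\mathsf N(u,v)|\le|p||q|\,\hat h(p+q),\qquad\sum_{|r|\le2L}\hat h(r)^2\le C\|h\|_L^2 .
\end{equation}
Since $\sum_{p+q=r}|p|^{-1}|q|^{-1}\le t$, each of the three arrays on the left has $\|\cdot\|_*^2\le C\kappa^2t$.

By~\eqref{eq:ibp}, $V_uX(v)=H(du,dv)+Y_1+Y_2$, where $Y_1=\Ht(dv,u)-H(dv,du)$ and $Y_2=-J([dv,u])$.
By~\eqref{eq:freeze} and Lemma~\ref{lem:bessel}(b), $\sum_p|p|^{-2}|Y_1|^2\le C(\Theta La)^2|q|^2$ for each $q$. Hence
$\|Y_1\|_*^2\le Ct(\Theta La)^2\le\kappa^2$. For $Y_2$, let $k$ be $2\pi$ times the $\mu$th unit vector and note that
\[
f_p\,df_q=\ee_{p+q}\bigl(i\chi^2q\cdot dx+\tfrac12d(\chi^2)\bigr),\qquad2\pi i\,\chi^2dx^\mu=\ee_{-k}\,d(\chi^2\ee_k)-d(\chi^2).
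\]
Also $\sum_{p+q=r,\,|p|\ge|q|}|p|^{-3}|q|^{-1}\le C|r|_+^{-2}$. So Lemma~\ref{lem:hminus} gives $\|Y_2\|_*^2\le C(\kappa^2+\kappa t)$.

By Cauchy--Schwarz, replacing each factor $V_uX(v)$ or $V_{u'}X(v')$ in~\eqref{eq:GG} and~\eqref{eq:FXX} by the
corresponding value of $H$ costs at most
\[
C\sqrt{\kappa^2t\,(\kappa^2+\kappa t)}+C(\kappa^2+\kappa t)\le C\Err .\qedhere
\]
\end{proof}

\subsection{The one-loop term}

For symmetric matrices $N,N'$ and $S\in\g$ define
\[
Q(N,N';S)=\sum_{T,T'}P_N([S,T],[S,T'])P_{N'}(T,T'),\qquad Q'(N,N')=\sum_{T,T'}(Tz\cdot NT'z)P_{N'}(T,T').
\]

\begin{lemma}[kernel]\label{lem:kernel}
There is a deterministic positive semidefinite symmetric matrix $(\nu_{cc'})$, independent of $A$ and $z$, with
$\nu_{cc'}\ge0$ and $\sum_{c'}\nu_{cc'}\le a^2(t+C)$, such that up to errors $O(\kappa^2)$
\[
2\B(P,P)=\sum_{c,c'}\nu_{cc'}\sum_\mu Q(N_c,N_{c'};A_\mu),\qquad\B'(P)=\sum_{c,c'}\nu_{cc'}Q'(N_c,N_{c'}).
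\]
\end{lemma}
\begin{proof}
Insert~\eqref{eq:fourier}. The bounds~\eqref{eq:hhat} hold for $P$ and $\mathsf N$ with $C\kappa^2$ in place of $C\|h\|_L^2$, and
$\sum_{p+q=r}|p|^{-1}|q|^{-2}\le C$. So the terms in which a derivative falls on $\chi$ total $O(\kappa^2)$. With
$\widehat N(r)=\sum_ca^2\chi_c^2\ee_r(x_c)N_c$, what remains of $\B(P,P)$ and of $\B'(P)$ is, respectively,
\[
\sum_r\sum_{\mu,\mu'}\omega_{\mu\mu'}(r)\sum_{T,T'}P_{\widehat N(r)}([A_\mu,T],[A_{\mu'},T'])P_{\widehat N(-r)}(T,T'),\qquad
\sum_r\omega(r)\,Q'(\widehat N(r),\widehat N(-r)),
\]
where
\[
\omega_{\mu\mu'}(r)=\sum_{p-q=r}\frac{(p\cdot q)^2p_\mu q_{\mu'}}{|p|^4|q|^4},\qquad\omega(r)=\sum_{p-q=r}\frac{p\cdot q}{|p|^2|q|^2}.
\]
The terms with $|p|\le2|r|$ or $|p|\ge L/2$ contribute $O(1)$. In the others, replacing $q$ by $p$ costs
$O(\sum_{|p|>2|r|}|r||p|^{-3})=O(1)$. Therefore $2\omega_{\mu\mu'}=\delta_{\mu\mu'}\hat\rho+O(1)$ and $\omega=\hat\rho+O(1)$, where
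\[
\hat\rho(r)=\frac1{2\pi}\int_1^L\Bigl(1-\frac{|r_1|}y\Bigr)_+\Bigl(1-\frac{|r_2|}y\Bigr)_+\frac{dy}y=\frac1{2\pi}\Bigl(\log\frac L{|r|_+}\Bigr)_++O(1).
\]
The $O(1)$ terms cost $C\sum_{|r|\le2L}|\widehat N(r)|^2\le C\kappa^2$. The function $\rho=\sum_r\hat\rho(r)\ee_r$ is a mixture of
periodized Fej\'er kernels, so $\rho\ge0$. Take $\nu_{cc'}=a^4\chi_c^2\chi_{c'}^2\rho(x_c-x_{c'})$, and note that
$\sum_{c'}a^2\rho(x_c-x_{c'})=\hat\rho(0)\le t+C$.
\end{proof}

\begin{lemma}[mixtures of spheres]\label{lem:algebra}
Let $N,N'\ge0$ have trace $\kappa$. Then
\begin{enumerate}
\item[(a)] $\Phi(P_N)=P_{\kappa I-2N}(A,A)$;
\item[(b)] $Q'(N,N')\le\tr(NN')+2\kappa\,z\cdot(N+N')z$;
\item[(c)] there is a symmetric matrix $\Psi=\Psi(N,N')$ such that $Q(N,N';S)\le P_\Psi(S,S)$ for all $S\in\g$,
\[
\Psi\ge\tr(NN')I-2\kappa(N+N'),\qquad
\tr\Psi=\begin{cases}(n-2)\kappa^2,&n\ge4,\\\frac12\bigl(3\kappa^2-\tr(NN')\bigr),&n=3.\end{cases}
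\]
\end{enumerate}
\end{lemma}
\begin{proof}
First let $N=ss\tp$ and $N'=s's'{}\tp$ for unit vectors $s,s'$, and put $k=s\cdot s'$. By~\eqref{eq:casimir},
$\sum_T|[S,T]s|^2=\tr(S\tp S)+(n-4)|Ss|^2$. This gives~(a), by linearity in $N$.

Next, $\sum_{T,T'}P_{N'}(T,T')\,T\otimes T'=\sum_i(s'\wedge\mathbf e_i)\otimes(s'\wedge\mathbf e_i)$. Hence $Q'=|kz-(s'\cdot z)s|^2$. By
bilinearity, in general
\[
Q'(N,N')=\tr(NN')-z\cdot(NN'+N'N)z+\kappa\,z\cdot N'z .
\]
Since $\pm(NN'+N'N)\le N^2+N'^2\le\kappa(N+N')$, this gives~(b).

Similarly $Q=\sum_i|[S,s'\wedge\mathbf e_i]s|^2$. This is the squared Hilbert--Schmidt norm of the matrix
$Ss'\,s\tp-(Ss'\cdot s)I-s'(Ss)\tp-kS$, so
\begin{equation}\label{eq:Q}
Q=|Ss|^2+|Ss'|^2+k^2\tr(S\tp S)-4k\,Ss\cdot Ss'+(n-4)(Ss\cdot s')^2 .
\end{equation}
Let $s_1,s_2$ be an orthonormal basis of a plane containing $s$ and $s'$. Then
\[
E:=ss\tp+s's'{}\tp-k(ss'{}\tp+s's\tp)=(1-k^2)(s_1s_1\tp+s_2s_2\tp),\qquad(Ss\cdot s')^2=(1-k^2)(Ss_1\cdot s_2)^2 .
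\]
Consequently $(Ss\cdot s')^2\le\frac12P_E(S,S)$. If $n=3$, then exactly
$(Ss\cdot s')^2=P_E(S,S)-\frac12(1-k^2)\tr(S\tp S)$. The bilinear extension of $E$ is
$E=\kappa(N+N')-NN'-N'N\ge0$. So~\eqref{eq:Q} gives $Q\le P_\Psi(S,S)$ with
\[
\Psi=\begin{cases}\kappa(N+N')+\tr(NN')I-2(NN'+N'N)+\frac{n-4}2E,&n\ge4,\\[2pt]
\frac12\bigl(\kappa^2+\tr(NN')\bigr)I-NN'-N'N,&n=3.\end{cases}
\]
The trace and the lower bound follow, using $\tr E=2\kappa^2-2\tr(NN')$ and $\tr(NN')\le\kappa^2$.
\end{proof}

\subsection{Three squares}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Since $\theta\ge\beta^{-2}$ and $\kappa\ge\beta^{-1}$, the errors of Lemma~\ref{lem:linear}, multiplied by $\theta$, are $O(\theta^2\Err)$.

\emph{First square.} From $\Var(J(A)-\theta G)\ge0$ and Lemmas~\ref{lem:linear} and~\ref{lem:quad},
\[
\Var J(A)\ge2\theta t\sum_ca^2\chi_c^2\av{\Phi(H_c)}-2\theta^2\av{\B(H,H)}-C\theta^2\Err .
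\]

\emph{Second square.} Evaluate the nonnegative form $D_c$ at $(1-(n-2)\theta t\chi_c^2)A+2\theta\,d\xi(x_c)$, take
expectations, and sum over $c$ with weights $a^2$. The two terms proportional to $\theta t\chi_c^2D_c(A,A)$ cancel. Those
with a factor $\theta^2t^2$ total $O(\theta^2t^2\kappa)$ by Lemma~\ref{lem:twosided}. So
\[
\av{D(A,A)}\ge2\theta t\sum_ca^2\chi_c^2\av{\Phi(D_c)}-4\theta^2\av{\B(D,H)}-C\theta^2\Err .
\]

Insert both bounds in~\eqref{eq:total}, with $H=P-D$. The linear terms add up to $\Phi(P_c)$. By~\eqref{eq:pos}, the
quadratic terms satisfy
\[
4\B(D,H)+2\B(H,H)=2\B(P,P)-2\B(D,D)\le2\B(P,P).
\]
Put $\bar N=\sum_ca^2\av{N_c}$. Lemmas~\ref{lem:kernel} and~\ref{lem:algebra} give
$H_\Lambda(A,A)\le P_{N^+}(A,A)+C\theta^2\Err$ for all unit $A$, where
\[
N^+=\bar N-2\theta t\sum_ca^2\chi_c^2\av{\kappa I-2N_c}+\theta^2\sum_{c,c'}\nu_{cc'}\av{\Psi(N_c,N_{c'})}.
\]
Since $\nu$ is positive semidefinite, the traceless parts of the $N_c$ contribute a nonnegative amount to
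$\sum\nu_{cc'}\tr(N_cN_{c'})$. This sum is therefore at least $(\kappa^2/n)\sum\nu_{cc'}$. Hence
$\sum\nu_{cc'}\tr\Psi\le\tau_n\kappa^2(t+C)$ for every $n\ge3$. As $\sum_ca^2\chi_c^2\ge1-\eta$,
\[
\tr N^+\le\kappa-2(1-\eta)(n-2)\theta\kappa t+\tau_n\theta^2\kappa^2t+C\theta^2\kappa^2 .
\]

\emph{Third square.} It remains to show that $N^+\ge-C\theta^2\Err\,I$. Put $y=z\cdot\bar Nz\ge0$ and
\[
U=y-2\theta t\kappa\sum_ca^2\chi_c^2+\theta^2\sum_{c,c'}\nu_{cc'}\av{\tr(N_cN_{c'})}.
\]
Evaluate the nonnegative matrix $N_c$ at $z+\theta\varpi(x_c)z$, take expectations, and sum over $c$. By~\eqref{eq:pos},
$\B'(H)\le\B'(P)$. Lemmas~\ref{lem:linear}--\ref{lem:algebra} and $\theta\kappa\le1$ then give
$0\le U+C\theta ty+C\theta^2\Err$. On the other hand, Lemma~\ref{lem:algebra}(c) gives $z\cdot N^+z\ge U-C\theta ty$. Thus
\[
z\cdot N^+z\ge-C\theta ty-C\theta^2\Err,\qquad\text{and also}\qquad z\cdot N^+z\ge y-C\theta t\kappa .
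\]
If $z\cdot N^+z<0$, the second bound gives $y\le C\theta t\kappa$, and the first then gives $z\cdot N^+z\ge-C\theta^2\Err$. So
$N^++C\theta^2\Err\,I$ is an admissible matrix in~\eqref{eq:kappa} for $\Lambda$.
\end{proof}

\begin{proposition}[small stiffness]\label{prop:small}
Let $0<\varepsilon\le\frac1{10}$. For all large $\beta$ there is $\ell_*\le\exp((1+\frac\varepsilon2)2\pi\beta/\gamma_n)$ with $\kappa(\ell_*)\le\beta^{-1/2}$.
\end{proposition}
\begin{proof}
Take $\eta=\varepsilon/20$ and $\ell_i=M^i\lceil\beta\rceil$. We construct numbers $\kappa_i\ge\kappa(\ell_i)+\beta^{-1}$, starting from
$\kappa_0=\beta+4$. Let $B$ be a large constant.

While $\kappa_i\ge Bt$, apply Proposition~\ref{prop:step} with $\theta=(n-2)/(\tau_n\kappa_i)$. It gives
\[
\kappa(\ell_{i+1})\le\kappa_i-(1-2\eta)\gamma_nt+C\sqrt t+Ct/B ,
\]
so we may take $\kappa_{i+1}=\kappa_i-(1-3\eta)\gamma_nt$. Since $\log M=2\pi t+O(\log\beta)$, this stage ends with
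$\log\ell_i\le(1+\frac\varepsilon3)2\pi\beta/\gamma_n$.

While $\beta^{-1/2}<\kappa_i<Bt$, take $\theta=\theta_0/t$ for a small constant $\theta_0\le1/B$. Then
$\kappa(\ell_{i+1})\le(1-\theta_0+CB\theta_0^2)\kappa_i$, so we may take $\kappa_{i+1}=(1-\theta_0/4)\kappa_i$. This stage has $O(\log\beta)$ steps
and adds $O(\sqrt\beta\log\beta)$ to $\log\ell_i$. Throughout, $\ell_i\le e^{10\beta}$, because $2\pi/\gamma_n\le8\pi/3$.
\end{proof}

\section{From small stiffness to decay: proof of Theorem~\ref{thm:main}}\label{sec:decay}

We may assume $\varepsilon\le\frac1{10}$. The hypothesis $|b_e|\le\beta$ weakens as $\beta$ grows, so it suffices to treat large
$\beta$, with $C=1$. Put $s=\lceil\beta^{100}\rceil\ell_*$, so that $\beta s\le\Xi(\beta)$. We now restore the perturbation $W$. Cells of
side $s$ are called \emph{blocks}, and $\Spin(n)$ acts on spins through $SO(n)$.

\begin{lemma}[cheap rotations]\label{lem:cheap}
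Let $\Lambda$ be a square of $4\times4$ blocks with arbitrary boundary spins. Let $\omega$ be the configuration on the block
rings, and $\varrho$ its density. Let $\phi:[0,1]^2\to\Spin(n)$ be smooth and equal to $1$ near the boundary. Then
\[
\Pp\Bigl(\Bigl|\log\frac{\varrho(\phi\omega)}{\varrho(\omega)}\Bigr|>\frac1{100}\Bigr)\le C_\phi\,\beta^{-1/4}.
\]
\end{lemma}
\begin{proof}
First let $W=0$. Tile $\Lambda$ by cells of side $\ell_*$, and let $\varrho_*$ be the density of their ring spins. For a smooth
compactly supported $f$, \eqref{eq:ibp} and~\eqref{eq:freeze} with $R=1$ give
$\av{X(fT)^2}=\av{\Ht(df\,T,fT)}\le C_f\beta^{-1/2}$. By linearity $\av{|X(u)|}\le C_u\beta^{-1/4}$, with $C_u$ controlled by the
first two derivatives of $u$.

Since $\pi_2(\Spin(n))=0$, there is a smooth path $\phi_\tau$ of such maps from $1$ to $\phi$. Put $u_\tau=\dot\phi_\tau\phi_\tau^{-1}$. As
$V_u\varrho_*=-X(u)\varrho_*$,
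\[
\|\varrho_*\circ\phi-\varrho_*\|_{L^1}\le\int_0^1\av{|X(u_\tau)|}\,d\tau\le C_\phi\beta^{-1/4}.
\]
Passing to the marginal on the block rings does not increase this norm. Markov's inequality now gives the
claim, even with $\frac1{200}$ in place of $\frac1{100}$. Restoring $W$ changes $\log\varrho$ by at most $Cs^2\Xi^{-2}\le C\beta^{-2}$,
uniformly.
\end{proof}

We use the following form of~\cite[Theorem~1]{BM}. Consider a Markov field with finitely many spin values on a
finite graph. Let $p_z$ bound the total variation distance between any two one-site conditional laws at $z$. Then
the laws of a given spin under two boundary conditions differ in total variation by at most the probability
that an open path joins its site to a neighbour of the boundary, when the sites are open independently with
probabilities $p_z$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k=\lfloor r/s\rfloor$. If $k\le1$ the bound is trivial. Otherwise condition on the boundary of $x+[-ks,ks]^2$, and
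tile this square by blocks with corners $x+sz$, $z\in\{-k,\dots,k\}^2$. Let $\omega$ be the configuration on the block rings,
and $Z_c(\omega)$ the partition function of block $c$.

\emph{Orientations.} Let $\widetilde\Gamma\subset\Spin(n)$ be the preimage of $\Gamma$. For $\alpha\in\widetilde\Gamma$ fix a smooth path
$\Pi_\alpha$ from $1$ to $\alpha$, constant near its ends, with $\Pi_1\equiv1$. Given an assignment $\mathbf g=(g_z)$ of elements of
$\widetilde\Gamma$ to the corners, define $\phi_{\mathbf g}=g_z\Pi_{g_z^{-1}g_{z'}}$ on each positively oriented block side $z\to z'$.
Since $\Spin(n)$ is simply connected, $\phi_{\mathbf g}$ extends smoothly into every block. We choose extensions that
depend only on the four corner values, are constant in the normal direction near the sides, and satisfy
$\phi_{\alpha\mathbf g}=\alpha\phi_{\mathbf g}$.

Let $g_z=1$ for $\|z\|_\infty=k$, and let the other $g_z$ be uniform and independent of each other and of $\omega$. Put
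$\tilde\omega=\phi_{\mathbf g}^{-1}\omega$. Given $\tilde\omega$, the field $\mathbf g$ has weight $\prod_cZ_c(\phi_{\mathbf g}\tilde\omega)$. It is a Markov
field for the graph in which corners of a common block are adjacent. By $\Gamma$-invariance of~\eqref{eq:model}, the
weight is invariant under $\mathbf g\mapsto\alpha\mathbf g$. So changing the boundary value of $\mathbf g$ from $1$ to $\alpha$ multiplies
$g_0$ by $\alpha$ in law. Now $\sigma_x=g_0\tilde\omega_x$ and $\sum_\alpha O\circ\alpha=0$. Therefore the conditional mean of $O(\sigma_x)$
given $\tilde\omega$ is at most $2\|O\|_\infty$ times the percolation probability above.

\emph{Bad corners.} Call a corner $z$ with $\|z\|_\infty\le k-2$ \emph{good} for $\tilde\omega$ if changing $g_z$ alone never
changes the logarithm of the weight by more than $\frac1{50}$, whatever the other orientations are. We can take
$p_z=\frac1{50}$ at good corners and $p_z=1$ at all others.

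Let $\Lambda_z$ be the square of $4\times4$ blocks centred at $z$, and $\varrho$ the conditional density of its block rings given
its boundary. Goodness involves only the $3\times3$ corners around $z$. So it can be tested on assignments
$\mathbf g',\mathbf g''$ that agree with $\mathbf g$ elsewhere, and the ratio of their weights is
\[
\varrho(\phi_{\mathbf g'}\phi_{\mathbf g}^{-1}\omega)\big/\varrho(\phi_{\mathbf g''}\phi_{\mathbf g}^{-1}\omega).
\]
The two maps here equal $1$ near $\partial\Lambda_z$ and belong to a finite family depending only on $\Gamma$. Let $E_z$ be the
event of Lemma~\ref{lem:cheap} for some map of this family. If $z$ is not good, then $\omega\in E_z$. The event $E_z$
depends only on the spins in $\Lambda_z$, and given the spins outside the interior of $\Lambda_z$ its probability is at most
$\zeta=C\beta^{-1/4}$. Corners congruent modulo $4$ have squares with disjoint interiors. Hence
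$\Pp(\bigcap_{z\in\mathcal Z}E_z)\le\zeta^{|\mathcal Z|/16}$ for every set $\mathcal Z$ of such corners.

\emph{Path count.} An open path from $0$ to a neighbour of the boundary contains a self-avoiding path of $k-1$
corners that starts at $0$ and stays in $\|z\|_\infty\le k-2$. Averaging over $\tilde\omega$, for large $\beta$,
\[
|\av{O(\sigma_x)}|\le2\|O\|_\infty\,8^{k-2}\bigl(\tfrac1{50}+\zeta^{1/16}\bigr)^{k-1}\le2\|O\|_\infty e^{1-k}\le15\|O\|_\infty e^{-r/s}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:aniso} and~\ref{cor:rate}]
Attach each single-ion term to the edge leaving its site to the right. Then $|W_e|\le2\beta\delta(\beta)$. Each $W_e$ is
invariant under the group $\Gamma$ of diagonal matrices in $SO(n)$, and $\sigma^i$ has zero $\Gamma$-average. For the
two-point bound, condition on the spins at distance at least $r=\|x-y\|_\infty$ from $x$. The one-point function
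vanishes by symmetry in finite volume, and by letting $r\to\infty$ in infinite volume.

For Corollary~\ref{cor:rate}, apply this with $\varepsilon/2$ in place of $\varepsilon$. If
$\beta\le(1-\varepsilon)\gamma_n|\log\delta|/(4\pi)$, then $2\beta\delta\,\Xi(\beta)^2\le C\delta^{\varepsilon/2}|\log\delta|\le1$ for small $\delta$. Exponential decay
excludes the polynomial lower bound of a BKT phase.
\end{proof}

\section{Long-range order: proof of Theorem~\ref{thm:order}}\label{sec:order}

Write $\phi=\sigma^1$ and $\ell=\lceil\delta^{-1/2}\rceil$, so that $\frac1{2\pi}\log\ell\le(1-\varepsilon)\beta/n+1$. Partition a torus $\mathbb T$ of side
$k\ell$, with $k$ even and large, into disjoint boxes $c$ of $\ell\times\ell$ sites. The model is reflection positive through
bonds. Gaussian domination~\cite{FSS} states that, for every function $h$ on the edges,
\begin{equation}\label{eq:GD}
\Bigl\langle\exp\sum_eh_e\nabla_e\phi\Bigr\rangle\le\exp\Bigl(\frac1{2\beta}\sum_eh_e^2\Bigr).
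\end{equation}
It also holds at $\delta=0$. The chessboard estimate~\cite[Theorem~4.1]{FILS} states that a reflection-symmetric box
event occurs in $j$ given boxes with probability at most $\Pp(\text{it occurs in all boxes})^{j/k^2}$.

Let $S_c$ and $q_c$ be the averages of $\phi$ and $\phi^2$ over $c$. For a domino $d=c\cup c'$ of adjacent boxes put
\[
Q_d=\tfrac12(q_c+q_{c'})-S_cS_{c'}=\frac1{2\ell^2}\sum_{x\in d}\Bigl(\phi_x-\frac{S_c+S_{c'}}2\Bigr)^2+\tfrac14(S_c-S_{c'})^2 .
\]
Call $d$ \emph{good} if $q_c,q_{c'}>(1-\frac\varepsilon3)/n$ and $Q_d<(1-\frac{2\varepsilon}3)/n$. Then $S_cS_{c'}>\varepsilon/(3n)$. Below, $c_0>0$
depends only on $n$ and $\varepsilon$.

\emph{Small $q_c$.} If $q_c\le(1-\frac\varepsilon3)/n$ in all boxes, then $\sum_e\phi_x\phi_y\le2|\mathbb T|(1-\frac\varepsilon3)/n$. At $\delta=0$,
symmetry and~\eqref{eq:GD} give $\av{\phi_x\phi_y}\ge\frac1n-\frac1{2\beta}$ on every edge. Jensen's inequality for the partition
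function therefore bounds the probability of this event by
$\exp(-2\beta\delta|\mathbb T|(\frac\varepsilon{3n}-\frac1{2\beta}))$. Since $\delta\ell^2\ge1$, any $j$ given boxes all have small $q_c$ with probability
at most $e^{-c_0\beta j}$.

\emph{Large $Q_d$.} The quadratic form $Q_d$ is nonnegative and vanishes on constants. So $Q_d=|B\nabla\phi|^2$ for a
matrix $B$ that acts on the edges inside $d$ and vanishes on the orthogonal complement of the gradients. The
Poincar\'e inequality gives $\|B\|\le C$. Summing the reciprocals of the nonzero Neumann eigenvalues of $d$ gives
$\tr(B\tp B)=\frac1{2\pi}\log\ell+O(1)$. Average~\eqref{eq:GD} over Gaussian $h$. For small $\theta>0$ and $j$ disjoint dominoes,
\[
\Bigl\langle\exp\Bigl(\theta\beta\sum_dQ_d\Bigr)\Bigr\rangle\le\det(I-2\theta B\tp B)^{-j/2}\le\exp\Bigl(j\theta(1+C\theta)\Bigl(\frac{(1-\varepsilon)\beta}n+C\Bigr)\Bigr).
\]
Choosing $\theta$ small in terms of $\varepsilon$, they all have $Q_d\ge(1-\frac{2\varepsilon}3)/n$ with probability at most $e^{-c_0\beta j}$.

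\emph{Contours.} Any $j$ dominoes include $j/7$ disjoint ones. After decreasing $c_0$, they all fail to be good with
probability at most $(Ce^{-c_0\beta})^j$. Suppose two boxes are not joined by a chain of good dominoes. Then there is a
dual cycle of dominoes that are not good, which surrounds one of the boxes or winds around the torus. By the
Peierls sum this has probability $o(1)$ as $\beta\to\infty$, uniformly in $k$ and in the boxes. Joined boxes have averages
of the same sign and of modulus at least $\varepsilon/(3n)$. Hence $\av{S_cS_{c'}}\ge\frac12(\varepsilon/(3n))^2$ for all $c\ne c'$, which
proves the theorem. \qed

\section{What is not reached}

\begin{remark}[the constant for $n=3$]
The factor $\frac34$ comes from the sign of $n-4$ in~\eqref{eq:Q}. For $n=3$ the matrix $N=\frac\kappa3I$ gives $\tr\Psi=\frac43\kappa^2$,
whereas a matrix of rank one gives $\kappa^2$. If the matrices $N_c$ of nearby cells were known to be close to a common
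matrix of rank one, the trace would drop at the predicted rate. We have not proved this. Heuristically,
$N=\frac\kappa3I$ describes non-collinear order, which frustrated couplings can produce. Our argument never uses the
signs of the couplings, and we expect that reaching $\gamma_3=1$ requires them.
\end{remark}

\begin{remark}[scope]
Theorem~\ref{thm:order} has $n$ where~\eqref{eq:pred} has $n-2$, and we prove no upper bound on the BKT threshold.
Theorem~\ref{thm:main} concerns observables with zero $\Gamma$-average, so it says nothing about energy correlations or
uniqueness of the Gibbs measure. For $n=4$, the error $O(\sqrt{\beta\log\beta})$ in the exponent in~\cite{OA4}
and~\cite[Theorem~1.5]{Pei} is finer than our $\varepsilon\beta$.
\end{remark}

\end{document}
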